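\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{maintheorem}{Main Theorem}
\newcommand{\lm}{{\ell m}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}

\title{Exact decay rates and complete asymptotics for linear waves\\ on a Schwarzschild black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every nonzero solution of $\Box_g\phi=0$ on a Schwarzschild black hole, with smooth data compactly supported in the exterior, satisfies $\phi=\Phi v^{-N}+O(v^{-N-1})$ for bounded $r$, including on the event horizon. The integer $N\ge3$ and the nonzero static solution $\Phi$ are computed from the data. No genericity is assumed, and every $N\geq 3$ occurs. We also expand $\phi$ to all orders and show that it is polyhomogeneous up to null infinity, which is the Schwarzschild case of a conjecture of Hintz. The proof combines the monodromy of the radial equation with an infinite family of identities on the event horizon.
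\end{abstract}

\tableofcontents

\section{Introduction}

The stability of the exterior of a black hole, and the nature of the singularity inside it, both depend on how perturbations behave at late times. The basic model is the wave equation
$$\Box_g\phi=0$$
on a Schwarzschild background. Luk \cite{Luk} commuted this equation with a scaling vector field and proved that $|\phi|\le C_{\delta,R}\,v^{-3/2+\delta}$ in $\{r\le R\}$, including on the event horizon. The rate has since been improved to the $v^{-3}$ predicted by Price \cite{Price}. For compactly supported data the leading term $cv^{-3}$ is also known \cite{AAG1,Hintz}.

Two questions remain. First, $c$ vanishes for many data, for example for time-symmetric data supported in the exterior. One can then look for the next coefficient, but the known theorems do not say that this search ends. They leave open the possibility of a nonzero wave with no tail at all. Second, one would like to know what follows the leading term. Hintz \cite[Remark 1.8]{Hintz} conjectured that there is a full polyhomogeneous expansion.

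We answer both questions on Schwarzschild. We find the exact decay rate of each solution with smooth compactly supported data, and show that it is a finite power whenever the data are nonzero and supported away from the horizon. We then give the expansion to all orders.

Sections 1.1 and 1.2 describe the spacetime and the solutions, and Section 1.3 states the results. Section 1.4 compares them with the flat case, Section 1.5 discusses earlier work, and Section 1.6 sketches the proof.

\subsection{Schwarzschild Spacetime}
We choose units in which the mass is $1$, and put
$$r^*=r+2\log(r-2),\qquad v=t+r^*,\qquad u=t-r^*,\qquad y=r-1,\qquad \Delta=r(r-2)=y^2-1.$$
Up to additive constants, $u$ and $v$ are twice the null coordinates of \cite{Luk}. The metric
$$g=-\Big(1-\frac2r\Big)dv^2+2\,dv\,dr+r^2d\sigma_{\mathbb S^2}$$
is smooth across the event horizon $\mathcal H^+=\{r=2\}$. The level sets of $\tau=v-r$ are spacelike and cross $\mathcal H^+$. We work in $\mathcal D=\{\tau\ge0,\ r\ge2\}$.

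\subsection{Wave Equation and Class of Solutions}
In the coordinates $(v,r,\omega)$ and $(\tau,r,\omega)$ the wave equation reads, respectively,
\begin{gather}
\partial_r(\Delta\partial_r\phi)+2r\partial_r(r\partial_v\phi)+\Delta_{\mathbb S^2}\phi=0,\label{wv}\\
\partial_r(\Delta\partial_r\phi)+(4r\partial_r+2)\partial_\tau\phi-r(r+2)\partial_\tau^2\phi+\Delta_{\mathbb S^2}\phi=0.\label{wt}
\end{gather}
A real solution is \emph{admissible} if it is smooth on $\mathcal D$, up to the boundary, and its data
$$(\phi_0,\phi_1)=(\phi,\partial_\tau\phi)|_{\tau=0}$$
vanish for $r\ge R_0$, for some $R_0\ge4$. The data need not vanish on the horizon. A solution with smooth data on $\{t=0\}$, compactly supported in $\{r>2\}$, becomes admissible after a time translation, and its data then vanish near $r=2$. This follows from finite speed of propagation. The radiation field of $\phi$ is $\mathcal R(u,\omega)=\lim_{r\to\infty}r\phi(u,r,\omega)$.

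Let $Y_\lm$ be real orthonormal spherical harmonics. The subscript $\lm$ denotes the coefficient of $Y_\lm$. With $\lambda=\ell(\ell+1)$, set
$$L_s=\partial_r\Delta\partial_r+2s(r^2\partial_r+r)-\lambda .$$
For $\Rea s>-\frac14$ there is a unique solution $f_\ell(s,r)$ of $L_sf=0$ that is smooth on $[2,\infty)$ and has $f_\ell(s,2)=1$ (Section 4.1). At $s=0$ it is the Legendre polynomial $P_\ell(y)$. To the data we attach the holomorphic functions
\begin{equation}\label{A}
A_\lm(s)=\int_2^\infty e^{s(2r^*-r)}f_\ell(s,r)\big[r(r+2)(\phi_1+s\phi_0)-(4r\partial_r+2)\phi_0\big]_\lm\,dr=\sum_{k\ge0}A_{\lm,k}\,s^k .
\end{equation}
Let $k_\lm\in\{0,1,\dots,\infty\}$ be the order of vanishing of $A_\lm$ at $0$. Define
$$N=\min_{\ell,m}\,(2\ell+3+k_\lm),\qquad N'=\min_{\ell,m}\,(\ell+2+k_\lm),\qquad w_\ell=\frac{(2\ell-1)!!\,(2\ell+1)!!}{\ell!},$$
with $(-1)!!=1$.

\subsection{Statement of the Main Theorems}
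The first theorem gives the decay rate of every admissible solution.

\begin{maintheorem}
Let $\phi$ be admissible.
\begin{enumerate}
\item \emph{Exact Decay Rate.} If $N=\infty$, then $\phi=0$ in $\mathcal D\cap\{v\ge R_0\}$. If $N<\infty$, then for every $R$,
$$\phi=\Phi\,v^{-N}+O(v^{-N-1})\quad\mbox{for }2\le r\le R,\qquad\quad \mathcal R=\Theta\,u^{-N'}+O(u^{-N'-1}\log u),$$
where
\begin{align*}
\Phi&=4\,(N-1)!\sum_{2\ell+3\le N}\sum_m(-1)^{N+\ell}\,w_\ell^{-2}A_{\lm,N-2\ell-3}\,P_\ell(y)Y_\lm,\\
\Theta&=2\,(-1)^{N'+1}(N'-1)!\sum_{\ell+2\le N'}\sum_m w_\ell^{-1}A_{\lm,N'-\ell-2}\,Y_\lm .
\end{align*}
The static solution $\Phi$ does not vanish identically on any sphere $r=\mathrm{const}\ge2$, and $\Theta\not\equiv0$.

\item \emph{Existence of a Tail.} If $\phi\not\equiv0$ and its data vanish to infinite order at $r=2$, then $N<\infty$. This is false if infinite order is replaced by any finite order.

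\item \emph{Occurrence of All Tails.} Let $n\ge3$, and let $\Phi_*$ be a nonzero real combination of the functions $P_\ell(y)Y_\lm$ with $2\ell+3\le n$. There are data, supported in any prescribed open interval of radii in $(2,\infty)$, for which $N=n$ and $\Phi=\Phi_*$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Suppose that two admissible solutions have data supported away from the horizon. If their difference decays faster than every power on one cylinder $r=\mathrm{const}$, or on $\mathcal H^+$, or at null infinity, then by parts 1 and 2 they are equal. Thus the tail determines the wave.
\end{remark}

The second theorem continues the expansion in the region considered in \cite{Luk}. Let
$$b_\ell=\frac{2(15\lambda-11)}{(2\ell+1)(4\lambda-3)}>0,$$
and define numbers $\gamma_{\ell,j}$ by
\begin{equation}\label{gamma}
\sum_{j\ge0}\gamma_{\ell,j}\eta^j=\begin{cases}e^{2b_\ell\eta},&\ell\ge1,\\[2pt] 49\big(9e^{-14\eta/3}-2e^{14\eta/3}\big)^{-2},&\ell=0.\end{cases}
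\end{equation}
They are all positive, since the second function equals $\frac{49}{81}\sum_{n\ge1}n(\frac29)^{n-1}e^{28n\eta/3}$ near $0$. We write $\Omega^\alpha$ for a product of rotation vector fields.

\begin{maintheorem}
Let $\phi$ be admissible with $N<\infty$.
\begin{enumerate}
\item \emph{Expansion to All Orders.} There are functions $\Phi_{n,j}\in C^\infty([2,\infty)\times\mathbb S^2)$ such that, for all $K\ge N$ and all $R,a,b,\alpha$,
$$\Big|(v\partial_v)^a\partial_r^b\Omega^\alpha\Big(\phi-\sum_{n=N}^K\ \sum_{0\le j\le (n-N)/2}\Phi_{n,j}\frac{\log^jv}{v^n}\Big)\Big|\le C\,\frac{(\log v)^{\lfloor(K+1-N)/2\rfloor}}{v^{K+1}}$$
in $\mathcal D\cap\{r\le R\}$. Each $\Phi_{n,j}$ contains only harmonics with $2\ell+3\le n$.

\item \emph{Sharpness of the Logarithms.} Let $\Phi^{(\ell)}$ be the part of $\Phi$ of degree $\ell$. For every $j\ge0$,
$$\Phi_{N+2j,j}=(-1)^j\frac{(N+2j-1)!}{(N-1)!}\sum_\ell\gamma_{\ell,j}\,\Phi^{(\ell)}\not\equiv0 .$$
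In particular, the expansion never terminates.
\end{enumerate}
\end{maintheorem}

The third theorem covers the rest of the exterior. In $\{u\ge1,\ r\ge R_0\}$ we use the coordinates $(u,y,\omega)$ and the scaling vector field $S=u\partial_u+y\partial_y$. We write $O_b(x)$ for a function bounded by $Cx$ together with each of its derivatives along $u\partial_u$, $y\partial_y$ and the rotations. Put
$$p_n(X)=\prod_{i=0}^n(X+i)^{i+1}.$$

\begin{maintheorem}
Let $\phi$ be admissible and $\psi=r\phi$. For every $n\ge1$, in $\{u\ge1,\ r\ge R_0\}$,
\begin{gather*}
p_n(u\partial_u)\psi=O_b\Big(\Big(\frac y{u+y}\Big)^n\Big),\qquad
p_n(S)\psi=O_b\Big(\Big(\frac1u+\frac1y\Big)^n\Big),\\
\prod_{i=0}^{n-1}(y\partial_y+i)\,\psi=O_b\Big(\Big(\frac u{u+y}\Big)^n\Big).
\end{gather*}
\end{maintheorem}

\begin{remark}
The three weights are defining functions for the three boundary faces of the compactification in \cite{Hintz}. These correspond to $u\to\infty$ with $r$ fixed, $u\to\infty$ with $r/u$ fixed, and null infinity. Near the two corners one has coordinates $(1/y,y/u)$ and $(1/u,u/y)$, and up to sign our vector fields are the Euler vector fields of these coordinates. The estimates are therefore the standard characterization of polyhomogeneity \cite{Melrose}: integrating them gives joint expansions in powers and logarithms of the coordinates. Together with Main Theorems 1 and 2, they prove Hintz's conjecture on Schwarzschild for smooth compactly supported data.
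\end{remark}

\begin{remark}
Our data are more special than the weighted energy class of \cite{Luk}, and we do not track how the constants depend on them. We make no claim about rotating black holes.
\end{remark}

\subsection{The Case of Minkowski Spacetime}
On $\mathbb R^{3,1}$ the strong Huygens principle makes a solution with compactly supported data vanish in $\{r\le R\}$ after a finite time. Every such solution is thus in the first case of Main Theorem 1.1. On Schwarzschild, no nonzero solution with data supported away from the horizon is in that case. The tail is produced by the mass term in the metric at large $r$. The fact that it cannot be cancelled will come from the horizon.

On Minkowski spacetime the scaling vector field maps solutions to solutions. On Schwarzschild it does not, and \cite{Luk} shows that the resulting error can be controlled after one commutation. Main Theorem 3 shows that suitable polynomials in $S$ gain arbitrarily many powers of $1/u+1/y$.

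\subsection{Some Known Results on Late-Time Tails}
Boundedness is due to Kay--Wald \cite{KW}. Pointwise decay was proved by Blue--Sterbenz \cite{BS} and Dafermos--Rodnianski \cite{DR}, and improved in \cite{Luk}. The upper bound $t^{-3}$ was obtained by Tataru \cite{Tataru} and Donninger--Schlag--Soffer \cite{DSS}.

The closest results to ours are those of Angelopoulos--Aretakis--Gajic and Hintz. The leading term was found in \cite{AAG1} and, for Kerr as well, in \cite{Hintz}. The generically sharp rate $v^{-2\ell-3}$ for the harmonics of degree at least $\ell$ is proved in \cite{Hintz,AAG3}; see also Ma--Zhang \cite{MZ}. It is observed in \cite{AAG3} that when the leading coefficient vanishes, the argument can be repeated to gain one power. The first logarithmic correction to a spherically symmetric radiation field is obtained in \cite{AAG2}. Luk--Oh \cite{LO} treat dynamical backgrounds, and Aretakis \cite{Aretakis} treats data with power-law behavior at spatial infinity. In these works a lower bound requires that a particular coefficient be nonzero. To our knowledge, neither Main Theorem 1.2 nor an expansion of the full solution to all orders has been proved before.

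Polyhomogeneous expansions are known in other geometries, which do not include Schwarzschild \cite{BVW,GHS}. Baskin--Wang \cite{BW} proved support theorems for radiation fields on Schwarzschild. Masaood \cite{Masaood} constructed horizon-regular solutions that do not radiate to null infinity.

In the physics literature, the tail of one harmonic is written as an integral along a branch cut, following Leaver \cite{Leaver}. Casals--Ottewill \cite{CO} used the series of Mano--Suzuki--Takasugi \cite{MST} to compute four orders of this integral, found the term $t^{-2\ell-5}\log t$, and described how to continue; see \cite{CKNO} for Kerr. Our formula for the jump across the cut is a version of theirs. The number $b_\ell$ is the second-order coefficient of the renormalized angular momentum of \cite{MST}. Monodromy is a familiar tool in black hole scattering \cite{CLMR}. The determinants in Section 6 are those that define ``pole-skipping'' in holography \cite{BDV}.

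\subsection{Outline of the Proof}
By the known form of Price's law, only finitely many harmonics matter up to any given order. For each of them we take the Laplace transform in time. All of its singularity at $s=0$ comes from the outgoing solution $G$ of the radial equation.

The solution $G$ is naturally a function of $s$ and $z=sy$, and it is single-valued in $s$ when $z$ is fixed. Taking $s$ once around $0$ therefore has the same effect as taking $y$ once around $\infty$. The monodromy in $y$ is $I+O(s^2)$. Dividing out its logarithm leaves a removable singularity, so $G$ is a \emph{convergent} series in $s$ and $s^2\log s$ (Section 4). The tail of the harmonic is then, up to $O(v^{-\infty})$, an integral
$$\int_0^\epsilon e^{-\sigma v}\,\sigma^{2\ell+2}\,\mathcal G_\ell(\sigma,\sigma^2\log\sigma)\,A_\lm(-\sigma)\,f_\ell(-\sigma,r)\,d\sigma,$$
with $\mathcal G_\ell$ holomorphic and $\mathcal G_\ell(0,0)\ne0$ (Section 5).

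Since $A_\lm$ is holomorphic, either there is a power tail or $A_\lm\equiv0$. In the second case the wave falls entirely into the black hole in finite advanced time. Suppose in addition that its data are flat at the horizon. The transversal derivatives of the equation on $\mathcal H^+$ then give, for each $n\geq 1$, a square linear system for moments with weight $e^{nv/4}$. For odd $n$ its determinant is an odd integer. These moments therefore vanish, and this forces the solution to vanish (Section 6). The theorems are assembled in Section 7.

\section{Notations}
In Sections 4--6 we fix $(\ell,m)$ and drop it from $f$, $A$, $P$ and $Q$. Here $Q=Q_\ell(y)$ is the Legendre function of the second kind. It is single-valued in $|y|>1$, and
$$Q\sim\frac{\ell!}{(2\ell+1)!!}\,y^{-\ell-1}\qquad\mbox{as }y\to\infty.$$
For functions of $r$ we set $[R_1,R_2]=\Delta(R_1'R_2-R_1R_2')$, so that $[P,Q]=1$. Constants may depend on $\ell$, $m$ and $\phi$.

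We write $\mathbb D_\epsilon=\{0<|s|\le\epsilon,\ |\arg s|\le\pi\}$, with the two sides of the slit kept distinct. A superscript $\pm$ denotes the value at $s=\sigma e^{\pm i\pi}$. The radius $\epsilon$ will be decreased finitely many times for each harmonic.

By \emph{interpolation} we mean the inequality $\|h\|_{C^j}\le C\|h\|_{C^0}^{1-j/J}\|h\|_{C^J}^{j/J}$ on a unit cube. It shows that if all derivatives of $h$ are bounded and $h=O(x)$ on such a cube, with $x\le 1$, then all derivatives are $O(x^\theta)$ for each $\theta<1$.

\section{Estimates for $\phi$}
For $r\ge R_0$ we extend $\phi$ by zero to $\tau<0$. The extension is smooth, and it vanishes for $u\le u_0=R_0-2r^*(R_0)$. The following are the only decay results that we quote. We write $\phi_{\ge L}$ for the projection to degrees $\ell\ge L$, and $\langle u\rangle=(1+u^2)^{1/2}$.

\begin{theorem}[Hintz; Angelopoulos--Aretakis--Gajic]\label{known}
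Let $\phi$ be admissible and $R<\infty$.
\begin{enumerate}
\item \cite[Theorem 1.2]{Hintz} For all $a,b,\alpha$,
$$|(v\partial_v)^a\partial_r^b\Omega^\alpha\phi|\le Cv^{-3}\quad(r\le R),\qquad
|(\langle u\rangle\partial_u)^a(r\partial_r)^b\Omega^\alpha(r\phi)|\le C\langle u\rangle^{-2}\quad(r\ge R_0).$$
The first bound is in the coordinates $(v,r,\omega)$ and the second is in $(u,r,\omega)$. The radiation field exists and satisfies the second bound with $b=0$.
\item \cite[Theorem 2.1]{AAG3} For every $L\ge1$,
$$|\phi_{\ge L}|\le Cv^{-2L-3}\quad(r\le R),\qquad |r\phi_{\ge L}|\le C\langle u\rangle^{-L-2}\quad(r\ge R_0).$$
\end{enumerate}
\end{theorem}

These papers pose their data on other hypersurfaces. For \cite{Hintz}, a cutoff in $\tau$ turns $\phi$ into the forward solution for a smooth compactly supported source. This is the problem solved there; see also his Remark 1.5, which allows one to use Duhamel's formula. The hypersurfaces in \cite{AAG3} end in an outgoing cone, which we take outside the support of $\phi$. That paper states its asymptotics when a certain linear functional of the data is nonzero. The upper bounds hold in general, since any datum is a difference of two such data.

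\section{The Radial Equation}
If $L_sh=0$, then $R=e^{sr^*}h$ satisfies
\begin{equation}\label{rad}
(\Delta R')'=(\lambda+s^2\kappa)R,\qquad \kappa(y)=\frac{(y+1)^3}{y-1}.
\end{equation}
The bracket of two solutions of \eqref{rad} is constant. In the variable $z=sy$, the function $U=\sqrt\Delta\,R$ satisfies
\begin{equation}\label{zeq}
U_{zz}=q_s(z)U,\qquad q_s(z)=\frac{(z+s)^2}{(z-s)^2}+\frac\lambda{z^2-s^2}-\frac{s^2}{(z^2-s^2)^2}.
\end{equation}
We will use that
\begin{equation}\label{qb}
|q_s(z)-\lambda z^{-2}|\le C(1+|s|^2|z|^{-4})\qquad\mbox{for }|z|\ge2|s|.
\end{equation}

\begin{lemma}\label{ode}
Suppose $U''=(\lambda x^{-2}+E)U$ on $[x_0,x_1]\subset(0,\infty)$, with $\int x|E|\,dx\le C_0$. Let $I=|U|+x|U'|$. Then
$$I(x)\le C(x_1/x)^\ell I(x_1),\qquad I(x)\le C(x/x_0)^{\ell+1}I(x_0),$$
where $C$ depends only on $\ell$ and $C_0$.
\end{lemma}
\begin{proof}
The variation of constants kernel is $(x^{\ell+1}\xi^{-\ell}-x^{-\ell}\xi^{\ell+1})/(2\ell+1)$. The kernel and its $x\partial_x$ derivative are $O(\xi(\xi/x)^\ell)$ for $x\le\xi$, and $O(\xi(x/\xi)^{\ell+1})$ for $x\ge\xi$. Apply Gronwall's inequality to $x^\ell I$ and to $x^{-\ell-1}I$.
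\end{proof}

\subsection{Solutions Regular at the Event Horizon}
We have
\begin{equation}\label{sa}
e^{2sr^*}L_s=\partial_r\,e^{2sr^*}\Delta\,\partial_r+e^{2sr^*}(2sr-\lambda),\qquad e^{2sr^*}=e^{2sr}(r-2)^{4s}.
\end{equation}
Let $\Rea s>-\frac14$, and let $h$ and $J$ be smooth on $[2,\infty)$. Integrating from $r=2$ shows that $L_sh=-J$ is equivalent to
$$h'(r)=\frac1r\int_0^1\theta^{4s}e^{2s(r_\theta-r)}\big((\lambda-2sr_\theta)h(r_\theta)-J(r_\theta)\big)\,d\theta,\qquad r_\theta=2+\theta(r-2).$$
Once $h(2)$ is given, this is a Volterra equation. Picard iteration gives a unique continuous solution, and the formula shows that it is smooth. If $J$ is holomorphic in $s$, then so is $h$, with values in each $C^k([2,R])$. Taking $J=0$ and $h(2)=1$ defines $f$. We put $F=e^{sr^*}f$.

Apply Lemma \ref{ode} to $\sqrt\Delta\,F$ on $[2,y]$, using \eqref{qb}. Since $sr^*$ is bounded when $|s|y\le1$, we obtain
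\begin{equation}\label{Fb}
|r\,e^{2sr^*}f(s,r)|\le Cy^{\ell+1}\qquad\mbox{for }y\ge3,\quad |s|\le\frac1{2y}.
\end{equation}

\subsection{The Outgoing Solution}
\begin{proposition}\label{out}
Equation \eqref{zeq} has a solution $U(s,z)=e^{-z}z^{-2s}V(s,z)$ which is holomorphic for $|s|<\frac14$ and $z$ in the universal cover of $\{|z|>|s|\}$, and for which $V\to1$ as $z\to+\infty$. For $|\arg z|\le\pi$ and $|s|\le|z|/2$, it satisfies
\begin{equation}\label{Vb}
|V|\le C\max(1,|z|^{-\ell}),\qquad\mbox{and}\qquad |U|+|zU_z|\le C|z|^{-\ell}\ \mbox{ if }|z|\le1 .
\end{equation}
\end{proposition}
\begin{proof}
The equation for $V$ is
$$V''-\Big(2+\frac{4s}z\Big)V'=EV,\qquad E=q_s-1-\frac{4s}z-\frac{4s^2+2s}{z^2},$$
and $E=O(|z|^{-2})$ for $|z|\ge1$. Let $\mathcal S$ be the set of $z$ at distance at least $1$ from $(-\infty,0]$. It is preserved by translation to the right. On $\mathcal S$ we solve
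$$V(z)=1+\int_0^\infty K(z,t)\,(EV)(z+t)\,dt,\qquad K(z,t)=\int_0^te^{-2(t-t')}\Big(\frac{z+t'}{z+t}\Big)^{4s}dt'.$$
Since $|\log(z+t')-\log(z+t)|\le t-t'$, we have $|K|\le1$. Also $\int_0^\infty|E(z+t)|\,dt$ is bounded on $\mathcal S$. Picard iteration gives a bounded solution, holomorphic in $(s,z)$, which tends to $1$ as $z\to+\infty$. Its derivative
$$V'(z)=-\int_0^\infty e^{-2t}\Big(\frac z{z+t}\Big)^{4s}(EV)(z+t)\,dt$$
is bounded too. We continue $U$ analytically by \eqref{zeq}.

The remaining points with $|z|\ge1$ and $|\arg z|\le\pi$ have $\Rea z<0$ and $|\Ima z|<1$. Each is joined to $\mathcal S$ by a vertical segment of length at most $1$, on which the equation for $V$ has bounded coefficients. Hence $V$ and $V'$ are bounded there as well.

For $2|s|\le|z|\le1$, apply Lemma \ref{ode} along the ray from $z$ to $z/|z|$, using \eqref{qb}. This gives the second estimate in \eqref{Vb}. It implies the first, because $e^zz^{2s}$ is bounded in this range.
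\end{proof}

At $s=0$ the equation is $U''=(1+\lambda z^{-2})U$, and
$$U_0(z):=U(0,z)=e^{-z}\sum_{j=0}^\ell\frac{(\ell+j)!}{j!\,(\ell-j)!}(2z)^{-j}.$$
This function is single-valued, and $U_0\sim(2\ell-1)!!\,z^{-\ell}$ at $0$. For $s$ in the universal cover of a small punctured disc, define
$$G(s,y)=\frac{s^\ell\,U(s,sy)}{\sqrt\Delta},\qquad W(s)=[F,G].$$

\begin{proposition}\label{stokes}
$[G^+,G^-]=8\pi i(-1)^\ell\sigma^{2\ell+2}\,T(\sigma)$, where $T$ is holomorphic near $0$ and $T(0)=1$.
\end{proposition}
\begin{proof}
Let $U^\pm$ be the branches of $U(s,\cdot)$ at $z=e^{\pm i\pi}$. Their Wronskian $\mathcal T(s)=U^+_zU^--U^+U^-_z$ is holomorphic in $s$, and
$$[G^+,G^-]=(-\sigma)^{2\ell+1}\,\mathcal T(-\sigma).$$
On $|z|=1$ we have $U=U_0+O(s)$ in $C^1$, and $q_s-q_0=4s/z+O(s^2)$. Also $(U_zU_0-UU_0')'=(q_s-q_0)UU_0$. Therefore
$$\mathcal T(s)=\big(U_zU_0-UU_0'\big)\Big|_{e^{-i\pi}}^{e^{i\pi}}+O(s^2)=4s\oint U_0^2\,\frac{dz}z+O(s^2).$$

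It remains to show that the constant Laurent coefficient of $U_0^2$ is $(-1)^\ell$. Write $U_0=U_1+U_2$, where $U_1$ has parity $(-1)^\ell$ and $U_2$ has the opposite parity. Both solve the equation, whose indicial roots are $-\ell$ and $\ell+1$. Hence $U_2=O(z^{\ell+1})$. Since $U_1U_2$ is odd, $U_0^2$ has the same constant term as
$$U_1^2-U_2^2=(-1)^\ell\,U_0(z)U_0(-z).$$
Finally, $U_0(z)U_0(-z)$ is a polynomial in $1/z$ with constant term $1$.
\end{proof}

\subsection{Monodromy}
\begin{proposition}\label{mono}
The Cauchy data of $G(s,\cdot)$ at $y=3$ are holomorphic functions of $(s,s^2\log s)$ near $(0,0)$. In particular, $W(s)=\mathcal W(s,s^2\log s)$ with $\mathcal W$ holomorphic. Moreover,
\begin{equation}\label{W0}
\mathcal W(0,0)=w_\ell,\qquad \frac{w_\ell^2}{\mathcal W(0,\eta)^{2}}=\sum_{j\ge0}\gamma_{\ell,j}\eta^j .
\end{equation}
\end{proposition}
\begin{proof}
We describe a solution $R$ of \eqref{rad} by the vector $X=([R,Q],[P,R])^T$. Thus $R=X_1P+X_2Q$ and $R'=X_1P'+X_2Q'$, and
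$$\frac{dX}{dy}=s^2\mathcal N X,\qquad \mathcal N=\kappa\begin{pmatrix}PQ&Q^2\\-P^2&-PQ\end{pmatrix}.$$
The matrix $\mathcal N$ is single-valued and holomorphic in $|y|>1$. Let $B_0$ be its Laurent coefficient of $y^{-1}$. The monodromy $\mathcal M(s)$ counterclockwise around $|y|=3$ is entire in $s$, and equals $I+2\pi is^2B_0+O(s^4)$. So for small $s$,
$$\mathcal M(s)=\exp\big(2\pi is^2B(s)\big),\qquad B\mbox{ holomorphic},\quad B(0)=B_0.$$

Let $X(s)$ be the vector of $G(s,\cdot)$ at $y=3$. Since $U$ is single-valued in its first argument, $G(se^{2\pi i},y)=G(s,ye^{2\pi i})$. That is, $X(se^{2\pi i})=\mathcal M(s)X(s)$. Consequently
$$X^0(s)=\exp\big(-s^2\log s\,B(s)\big)X(s)$$
is single-valued. It is bounded on $\mathbb D_\epsilon$ by \eqref{Vb}, so it extends holomorphically to $s=0$. Hence
$$X(s)=e^{\eta B(s)}X^0(s),\qquad\eta=s^2\log s,$$
which proves the first assertion.

We next compute $X^0(0)=(\alpha,\beta)^T$. As $s\downarrow0$, the function $G$ tends to $\alpha P+\beta Q$ in $C^1_{\rm loc}$. By \eqref{Vb} the limit is $O(y^{-\ell-1})$, so $\alpha=0$. To find $\beta$, consider
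$$I(z)=\frac{z^\ell\big((\ell+1)U-zU_z\big)}{2\ell+1},\qquad I'(z)=-\frac{z^{\ell+1}(q_s-\lambda z^{-2})U}{2\ell+1}.$$
By \eqref{qb} and \eqref{Vb}, $|I(\delta)-I(sy)|\le C(\delta^2+y^{-2})$ for $0<2s\le sy\le\delta\le1$. Let $s\downarrow0$, and then let $\delta\downarrow0$ and $y\to\infty$. We find $(2\ell-1)!!=\beta\,\ell!/(2\ell+1)!!$, that is, $\beta=w_\ell$. Since $F=P$ at $s=0$, it follows that
$$\mathcal W(0,\eta)=w_\ell\,(e^{\eta B_0})_{22}.$$

Finally we compute $B_0$. We have $\kappa=y^2+4y+7+8/(y-1)$. The coefficient of $y^{-1}$ in $\kappa P^2$ is therefore $8P(1)^2=8$. In $\kappa Q^2$ it is $4$ if $\ell=0$, and $0$ otherwise. From $PQ=\frac12\int_{-1}^1P(x)^2(y-x)^{-1}dx$ we get
$$PQ=\frac1{(2\ell+1)y}+\frac{2\lambda-1}{(2\ell+1)(4\lambda-3)y^3}+O(y^{-5}),$$
so the coefficient of $y^{-1}$ in $\kappa PQ$ is $b_\ell$. Thus
$$B_0=\begin{pmatrix}b_\ell&4\delta_{\ell0}\\-8&-b_\ell\end{pmatrix}.$$
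For $\ell\ge1$ this gives $(e^{\eta B_0})_{22}=e^{-b_\ell\eta}$. For $\ell=0$ we have $b_0=\frac{22}3$ and $B_0^2=(\frac{14}3)^2I$. Then
$$(e^{\eta B_0})_{22}=\cosh\tfrac{14\eta}3-\tfrac{11}7\sinh\tfrac{14\eta}3=\tfrac17\big(9e^{-14\eta/3}-2e^{14\eta/3}\big).$$
Comparison with \eqref{gamma} proves \eqref{W0}.
\end{proof}

In particular, for small $\epsilon$ both $W$ and $1/W$ are bounded on $\mathbb D_\epsilon$.

\section{The Tail of a Spherical Harmonic}
The following lemma lets us use Theorem \ref{known}.1 in place of high-frequency estimates.

\begin{lemma}\label{taub}
Let $\psi$ be a measurable function on $\mathbb R$ with $|\psi|\le C_0$ and $\psi(t)=0$ for $t\le-C_0$. Suppose $|t^k\psi^{(k)}(t)|\le C_k$ for $t\ge C_0$ and all $k$. Suppose that for small $s>0$ the Laplace transform $\int e^{-st}\psi\,dt$ agrees with a function $\hat\psi$ that is continuous on $\mathbb D_\epsilon$, holomorphic inside it, and bounded by $C_0$. Then for every $K$, as $t\to\infty$,
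$$\psi(t)=\int_0^\epsilon e^{-\sigma t}\rho(\sigma)\,d\sigma+O(t^{-K}),\qquad \rho=-\frac{\hat\psi^+-\hat\psi^-}{2\pi i}.$$
The error bound depends only on $K$, $\epsilon$ and the $C_k$.
\end{lemma}
\begin{proof}
Let $\Psi$ be the integral for $t\ge0$, and $0$ for $t<0$. Since $\rho$ is bounded, $\Psi$ obeys derivative bounds of the same form as $\psi$. Its Laplace transform is $\int_0^\epsilon\rho(\sigma)(s+\sigma)^{-1}d\sigma$. By Cauchy's formula on $\mathbb D_\epsilon$, the Laplace transform of $\psi-\Psi$ equals
$$\frac1{2\pi i}\int_{|s'|=\epsilon}\frac{\hat\psi(s')}{s'-s}\,ds',$$
which is holomorphic in $|s|<\epsilon$.

Let $h=\chi\cdot(\psi-\Psi)$, where $\chi$ is smooth, vanishes for $t\le C_0+1$ and equals $1$ for $t\ge C_0+2$. The cutoff changes the Laplace transform by an entire function. So the Fourier transform $\mathcal Fh(\xi)$, which is the distributional boundary value on $\Rea s=0$, is smooth for $|\xi|<\epsilon$. For $k\ge j+2$ the function $\partial_t^k(t^jh)$ is integrable, so $\xi^k\partial_\xi^j\mathcal Fh$ is bounded. All derivatives of $\mathcal Fh$ are therefore integrable, and $t^Kh$ is bounded. Every bound used depends only on the stated constants.
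\end{proof}

\begin{proposition}\label{tail}
There is a function $\mathcal G(\sigma,\eta)$, holomorphic near $(0,0)$, with
$$\mathcal G(0,\eta)=4(-1)^{\ell+1}w_\ell^{-2}\sum_j\gamma_{\ell,j}\eta^j,$$
for which the following hold. Put
\begin{equation}\label{rho}
\rho(\sigma,r)=\sigma^{2\ell+2}\,\mathcal G(\sigma,\sigma^2\log\sigma)\,A(-\sigma)\,f(-\sigma,r).
\end{equation}
\begin{enumerate}
\item For small $\epsilon$ and every $K$, uniformly in $2\le r\le R$,
$$\phi_\lm=\int_0^\epsilon e^{-\sigma v}\rho(\sigma,r)\,d\sigma+O(v^{-K}).$$
\item For $r\ge R_0$ and small $s>0$, the Laplace transform in $u$ of $r\phi_\lm$ is
\begin{equation}\label{far}
\hat\psi(s,y)=\frac{A(s)}{W(s)}\,s^{\ell-2s}\,\tilde V(s,sy),\qquad \tilde V(s,z)=e^s\Big(1+\frac sz\Big)^{\frac12}\Big(1-\frac sz\Big)^{2s-\frac12}V(s,z).
\end{equation}
\item For small $\epsilon$ and every $K$, uniformly in $r\ge R_0$,
$$r\phi_\lm=\int_0^\epsilon e^{-\sigma u}\varrho(\sigma,y)\,d\sigma+O(u^{-K}),\qquad \varrho=-\frac{\hat\psi^+-\hat\psi^-}{2\pi i}=r\,e^{-2\sigma r^*}\rho .$$
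The function $\varrho$ is bounded.
\end{enumerate}
\end{proposition}
\begin{proof}
For small $s>0$, let $\hat\phi(s,r)=\int_r^\infty e^{-sv}\phi_\lm\,dv$. By Theorem \ref{known}.1 it is smooth on $[2,\infty)$ and is $O(e^{-sr})$. Taking the Laplace transform of \eqref{wt} in $\tau$ gives
$$L_s\hat\phi=-J,\qquad J=e^{-sr}\big[r(r+2)(\phi_1+s\phi_0)-(4r\partial_r+2)\phi_0\big]_\lm .$$
Let $h$ be the smooth solution of $L_sh=-J$ with $h(s,2)=0$, and put $H=e^{sr^*}h$. By Section 4.1, $h$ is holomorphic near $s=0$, and $\hat\phi=h+a(s)f$ for some number $a(s)$. By \eqref{sa}, $[H,F]'=-e^{2sr^*}fJ$. Hence
$$[H,F]=-A(s)\qquad\mbox{for }r\ge R_0.$$

For $r\ge R_0$ the function $e^{sr^*}\hat\phi=H+aF$ solves \eqref{rad} and grows at most polynomially. The solution $G$ decays exponentially, so by reduction of order every solution independent of $G$ grows exponentially. Thus $H+aF$ is a multiple of $G$. Taking brackets with $G$ and with $F$, we find
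\begin{equation}\label{aG}
a=-\frac{[H,G]|_{r=R_0}}{W},\qquad\qquad e^{sr^*}\hat\phi=\frac AW\,G\quad\mbox{for }r\ge R_0.
\end{equation}

By Proposition \ref{mono}, the first formula continues $\hat\phi=h+af$ to $\mathbb D_\epsilon$, boundedly for $r\le R$. The identity
$$[H,G^+][F,G^-]-[H,G^-][F,G^+]=[H,F][G^+,G^-]$$
gives
$$\hat\phi^+-\hat\phi^-=\frac{[G^+,G^-]}{W^+W^-}\,A(-\sigma)f(-\sigma,r),\qquad W^\pm=\mathcal W(-\sigma,\ \sigma^2\log\sigma\pm i\pi\sigma^2).$$
By Proposition \ref{stokes} this is $-2\pi i\rho$, with
$$\mathcal G(\sigma,\eta)=\frac{4(-1)^{\ell+1}T(\sigma)}{\mathcal W(-\sigma,\eta+i\pi\sigma^2)\,\mathcal W(-\sigma,\eta-i\pi\sigma^2)}.$$
The formula for $\mathcal G(0,\eta)$ follows from \eqref{W0}. Part 1 follows from Lemma \ref{taub} and Theorem \ref{known}.1.

Since $u=v-2r^*$, we have $\hat\psi=re^{2sr^*}\hat\phi$. Substituting the definition of $G$ into the second formula of \eqref{aG} gives \eqref{far}. By \eqref{Vb}, the right side of \eqref{far} is bounded on $\mathbb D_\epsilon$, uniformly in $y$. Part 3 now follows from Lemma \ref{taub} in the same way.
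\end{proof}

\section{Identities on the Event Horizon}
We now study the harmonics whose tail vanishes.

\begin{proposition}\label{vanish}
If $A_\lm\equiv0$, then $\phi_\lm=0$ in $\mathcal D\cap\{v\ge R_0\}$.
\end{proposition}
\begin{proof}
By \eqref{aG} and uniqueness for the Laplace transform, $\phi_\lm=0$ in $\mathcal D\cap\{r\ge R_0\}$. So its Cauchy data vanish on the half-line $\{r=R_0,\ v\ge R_0\}$. The function $r\phi_\lm$ solves a wave equation in $(t,r^*)$ with a bounded potential. We regard $r^*$ as the evolution variable. The domain of dependence of the half-line then contains $\{2<r\le R_0,\ v\ge R_0\}$, so $\phi_\lm$ vanishes there. It vanishes at $r=2$ by continuity.
\end{proof}

\begin{proposition}\label{rigid}
Suppose $\phi_\lm=0$ in $\mathcal D\cap\{v\ge R_0\}$, and its data vanish to infinite order at $r=2$. Then $\phi_\lm\equiv0$.
\end{proposition}
\begin{proof}
Since $\{\tau=0\}$ is noncharacteristic, all derivatives of $\phi_\lm$ vanish at $(v,r)=(2,2)$. They also vanish at $(v,r)=(R_0,2)$. In the coordinates $(v,r)$, define
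$$a_j(s)=\frac1{j!}\int_2^{R_0}e^{-sv}\,\partial_r^j\phi_\lm(v,2)\,dv,\qquad s\in\mathbb C.$$
Take the coefficient of $(r-2)^j$ in the Taylor expansion of \eqref{wv}, multiply by $e^{-sv}$ and integrate. There are no boundary terms, and we obtain
$$2(j+1)(j+1+4s)\,a_{j+1}+\big(j(j+1)-\lambda+4s(2j+1)\big)a_j+2sj\,a_{j-1}=0,\qquad j\ge0.$$

Let $s=-n/4$, where $n$ is an odd positive integer. The coefficient of $a_n$ in the equation with $j=n-1$ vanishes. The first $n$ equations therefore form a homogeneous tridiagonal system for $a_0,\dots,a_{n-1}$. Its leading principal minors satisfy $D_0=1$, $D_{-1}=0$ and
$$D_{j+1}=\big(j(j+1)-\lambda-n(2j+1)\big)D_j-nj^2(n-j)\,D_{j-1}.$$
The first coefficient is an odd integer, because $j(j+1)$ and $\lambda$ are even and $n$ is odd. The second is an even integer, because one of $j$ and $n-j$ is even. By induction every $D_j$ is odd. In particular $D_n\ne0$, and so
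$$a_0(-n/4)=\int_2^{R_0}e^{nv/4}\phi_\lm(v,2)\,dv=0\qquad\mbox{for all odd }n\ge1.$$
Thus $e^{v/4}\phi_\lm(v,2)$ is orthogonal on $[2,R_0]$ to all polynomials in $e^{v/2}$. By the Weierstrass approximation theorem, $\phi_\lm=0$ on $\mathcal H^+\cap\mathcal D$.

Multiplying \eqref{wt} by $\partial_\tau\phi_\lm$ gives
$$\frac d{d\tau}\int_2^\infty\big(r(r+2)(\partial_\tau\phi_\lm)^2+\Delta(\partial_r\phi_\lm)^2+\lambda\phi_\lm^2\big)\,dr=-8(\partial_\tau\phi_\lm)^2\big|_{r=2}=0 .$$
The integral vanishes for $\tau\ge R_0$, and hence for all $\tau\ge0$. So $\phi_\lm$ is independent of $\tau$, and is therefore zero.
\end{proof}

The hypothesis of infinite order cannot be weakened.

\begin{proposition}\label{example}
For every $k$ there is a nonzero admissible solution that vanishes for $v\ge R_0$ and whose data vanish to order $k$ at $r=2$.
\end{proposition}
\begin{proof}
In the null coordinates $v$ and $\bar u=-(r-2)e^{r/2-v/4}$, the spherically symmetric wave equation is $\partial_{\bar u}\partial_v(r\phi)=c\,r\phi$, with $c$ smooth up to $\bar u=0$. Given $h\in C_c^\infty((2,R_0))$, solve the characteristic problem in $\{\bar u\le0,\ v\le R_0\}$ with $\phi=h(v)$ on $\bar u=0$ and $\phi=0$ on $v=R_0$. The solution vanishes near $v=R_0$, so its extension by zero is admissible. The map $h\mapsto\phi$ is linear and injective on an infinite-dimensional space. Vanishing of the data to order $k$ imposes only finitely many linear conditions on $h$.
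\end{proof}

\section{Proof of the Main Theorems}
\subsection{Expansion in the Region $r\le R$}
We prove Main Theorem 2, with $\Phi$ defined by the formula in Main Theorem 1. Let $N_\lm=2\ell+3+k_\lm$. If $N_\lm=\infty$, then $\rho=0$. Otherwise \eqref{rho} is a series
$$\rho(\sigma,r)=\sum_{p,q\ge0}\rho_{pq}(r)\,\sigma^{N_\lm-1+p+2q}\log^q\sigma ,$$
which comes from a convergent power series in $(\sigma,\sigma^2\log\sigma)$, uniformly for $r\le R$. The $\rho_{pq}$ are smooth, and
\begin{equation}\label{top}
\rho_{0q}=4(-1)^{\ell+1+k_\lm}\,w_\ell^{-2}\,\gamma_{\ell,q}\,A_{\lm,k_\lm}\,P_\ell(y).
\end{equation}
Up to an exponentially small error,
$$\int_0^\epsilon e^{-\sigma v}\sigma^{n-1}\log^q\sigma\,d\sigma=\partial_n^q\big(\Gamma(n)v^{-n}\big)=v^{-n}\big((n-1)!\,(-\log v)^q+\mbox{lower powers of }\log v\big).$$
The terms with $N_\lm+p+2q>K$ sum to $O(\sigma^{K-1/2})$, and so contribute $O(v^{-K-1/2})$. Proposition \ref{tail}.1 therefore expands $\phi_\lm$, with this error, in terms $v^{-n}\log^jv$ with $N_\lm+2j\le n\le K$.

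Given $K$, we apply this to the finitely many harmonics with $\ell<K$, and use Theorem \ref{known}.2 for $\phi_{\ge K}$. This defines the $\Phi_{n,j}$. They do not depend on $K$, since only harmonics with $2\ell+3\le n$ contribute to them. The remainder $\mathcal E_K$ is $O(v^{-K-1/2})$.

All derivatives of $\mathcal E_K$ along $\partial_v$, $\partial_r$ and the rotations are bounded, by Theorem \ref{known}.1. By interpolation they are all $O(v^{-K})$. To obtain the bound stated in part 1, write $\mathcal E_K$ as $\mathcal E_{K+a+1}$ plus the explicit terms with $K<n\le K+a+1$. Each of these satisfies that bound.

The term $v^{-N-2j}\log^jv$ arises only from $N_\lm=N$, $p=0$ and $q=j$. For such a harmonic, $k_\lm=N-2\ell-3$, so the sign in \eqref{top} is $(-1)^{N+\ell}$. For the other harmonics with $2\ell+3\le N$ we have $A_{\lm,N-2\ell-3}=0$. This gives the formula in part 2, and in particular $\Phi_{N,0}=\Phi$. By the definition of $N$, at least one coefficient of $\Phi$ is nonzero. Since $\gamma_{\ell,j}>0$, none of the $\Phi_{N+2j,j}$ vanishes identically.\qed

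\subsection{Exact Decay Rates}
We prove Main Theorem 1. If $N=\infty$, then every $A_\lm$ vanishes identically, and Proposition \ref{vanish} applies to every harmonic. If $N<\infty$, the statement for $r\le R$ is Main Theorem 2 with $K=N$. The function $\Phi$ is nontrivial on each sphere because $P_\ell(y)>0$ for $y\ge1$.

For the radiation field, let $y\to\infty$ in \eqref{far} with $s>0$ fixed. By dominated convergence, the Laplace transform of $\mathcal R_\lm$ is $e^ss^{\ell-2s}A_\lm(s)/W(s)$. Lemma \ref{taub} applies, with density
$$-\frac{(-\sigma)^\ell e^{-\sigma}\sigma^{2\sigma}A_\lm(-\sigma)}{2\pi i}\Big(\frac{e^{2\pi i\sigma}}{W^+}-\frac{e^{-2\pi i\sigma}}{W^-}\Big).$$
We have $W^\pm=w_\ell+O(\sigma)$ and $W^+-W^-=O(\sigma^2)$. For $k=k_\lm<\infty$ the density is therefore
$$2(-1)^{\ell+k+1}\,w_\ell^{-1}A_{\lm,k}\,\sigma^{\ell+k+1}\big(1+O(\sigma|\log\sigma|)\big).$$
Integrate against $e^{-\sigma u}$, sum over $\ell<N'$, and use Theorem \ref{known}.2 for the other harmonics. This gives the asymptotics of $\mathcal R$. By the definition of $N'$, $\Theta\not\equiv0$. Part 1 is proved.

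Part 2 follows from Propositions \ref{vanish} and \ref{rigid}. The solutions in Proposition \ref{example} have $N=\infty$ by part 1, which gives its last sentence.

For part 3, take $\phi_0=0$. Then
$$A_{\lm,k}=\int r(r+2)\,e_k(r)\,(\phi_1)_\lm\,dr,\qquad\mbox{where}\qquad\sum_ke_k(r)s^k=(r-2)^{4s}e^{sr}f_\ell(s,r).$$
The $e_k$ are real analytic on $(2,\infty)$, and $e_k\sim(4\log(r-2))^k/k!$ as $r\downarrow2$. Hence they are linearly independent on every open interval. So finitely many $A_{\lm,k}$ can be prescribed at will by a smooth $\phi_1$ supported in a given interval. We take $(\phi_1)_\lm=0$ for $2\ell+3>n$. For the other harmonics we make $A_{\lm,k}=0$ for $k<n-2\ell-3$, and choose $A_{\lm,n-2\ell-3}$ to match $\Phi_*$.\qed

\subsection{Expansions up to Null Infinity}
We begin the proof of Main Theorem 3 with a lemma on power series. Let $D=\sigma\partial_\sigma$.

\begin{lemma}\label{series}
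Let $0<\delta,b\le1$, and let $\mathcal K(\sigma,\zeta)$ be holomorphic and bounded by $1$ for $|\sigma|\le\delta b$, $|\zeta|\le\delta$. Put $h(\sigma)=\mathcal K(\sigma,\sigma\log\sigma)$ and $x=\sigma/b$. There is $x_0=x_0(\delta)>0$ such that, for $0<x\le x_0$,
$$|D^jh|\le C_j,\qquad |p_n(-1-D)h|\le C_n\,x^{n-1/4}.$$
The constants do not depend on $b$ or $\mathcal K$.
\end{lemma}
\begin{proof}
Write $h=\sum c_{pq}\sigma^{p+q}\log^q\sigma$, where $|c_{pq}|\le\delta^{-p-q}b^{-p}$ by Cauchy's estimates. For $x\le1/e$ we have $\sigma|\log\sigma|\le x|\log x|$. So $D^j$ applied to a term with $p+q=a$ is bounded by $(1+2a)^j(x|\log x|/\delta)^a$. These bounds are summable when $x|\log x|\le\delta/2$. The operator $p_n(-1-D)$ contains the factor $(a-D)^{a+2}$ for each $0\le a\le n-1$, so it annihilates all terms with $a\le n-1$. The remaining terms sum to $O((x|\log x|)^n)$.
\end{proof}

\emph{The first two estimates.} Let $Z$ be $u\partial_u$ or $S$, and let $x_Z$ be $y/(u+y)$ or $1/u+1/y$ respectively. Fix a harmonic. Let $\chi$ be smooth, equal to $1$ on $[0,\epsilon/2]$ and to $0$ on $[\epsilon,\infty)$. By Proposition \ref{tail}.3,
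$$\psi_\lm=\Psi_\lm+O(u^{-K})\ \mbox{ for all }K,\qquad \Psi_\lm=\int_0^\infty e^{-\sigma u}\chi(\sigma)\varrho(\sigma,y)\,d\sigma.$$
We claim that
\begin{equation}\label{claim}
Z^j\Psi_\lm=O(1)\ \mbox{ for all }j,\qquad p_n(Z)\Psi_\lm=O\big(x_Z^{n+3/4}\big).
\end{equation}
When $Z=S$ we claim this only for $y$ larger than some $y_\lm$. The substitution $\sigma\mapsto e^{-t}\sigma$ shows that $Z$ acts on the integrand $\chi\varrho$ as $-1-D$. Here $D$ is taken at fixed $y$ if $Z=u\partial_u$, and at fixed $z=\sigma y$ if $Z=S$.

Let $Z=u\partial_u$. The first bound in \eqref{claim} holds because $\varrho$ is bounded. For the second we may therefore assume $y\le u$. Write $\chi(\sigma)=\chi(\sigma y)+(\chi(\sigma)-\chi(\sigma y))$. The second piece is supported in $\sigma\ge\epsilon/(2y)$, and contributes $O(e^{-\epsilon u/(4y)})$ to each $Z^j\Psi_\lm$. For the first piece we use $\varrho=re^{-2\sigma r^*}\rho$. By \eqref{rho} and \eqref{Fb}, this is a uniformly bounded holomorphic function of $(\sigma,\zeta=\sigma\log\sigma)$ on $|\sigma|\le\delta/y$, $|\zeta|\le\delta$, for some $\delta>0$. Lemma \ref{series} applies with $b=1/y$ and $x=\sigma y$, provided $\epsilon\le x_0$. Derivatives of the cutoff are supported where $x$ is bounded below, so they obey the same estimate. The contribution is at most
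$$C\int_0^\infty e^{-\sigma u}(\sigma y)^{n-1/4}\,d\sigma\le C(y/u)^{n+3/4}.$$

Let $Z=S$. By \eqref{far}, with $\zeta=\sigma\log\sigma$,
$$\hat\psi^\pm=\frac{A(-\sigma)\,(-\sigma)^\ell\,e^{2\zeta\pm2\pi i\sigma}\,\tilde V(-\sigma,e^{\pm i\pi}z)}{\mathcal W(-\sigma,\ \sigma\zeta\pm i\pi\sigma^2)}.$$
For fixed $z>0$ this is holomorphic in $|\sigma|\le\delta\min(1,z)$, $|\zeta|\le\delta$. By \eqref{Vb} it is bounded there, uniformly in $z$. Lemma \ref{series} applies with $b=\min(1,z)$ and $x=\max(\sigma,1/y)$, provided $\epsilon\le x_0$ and $y\ge1/x_0$. It gives the first bound in \eqref{claim}, and also
$$|p_n(S)\Psi_\lm|\le C\int_0^\infty e^{-\sigma u}\Big(\sigma+\frac1y\Big)^{n-1/4}d\sigma\le C\Big(\frac1u+\frac1y\Big)^{n+3/4}.$$
This proves \eqref{claim}.

Now put $\mathcal E=\psi-\sum_{\ell<n}\sum_m\Psi_\lm Y_\lm$. By Theorem \ref{known}.2, $\mathcal E=O(u^{-n-2})$. By Theorem \ref{known}.1 and \eqref{claim}, every $Z^j\mathcal E$ is bounded. Interpolation along the forward orbits of $Z$ gives $Z^j\mathcal E=O(u^{-n-1})$. Since $1/u\le2x_Z$, we conclude that
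$$p_n(Z)\psi=O\big(x_Z^{n+3/4}\big).$$
For $Z=S$ we have shown this when $y\ge\max_{\ell<n,\,m}y_\lm$. For smaller $y$ the weight is bounded below, and the estimate follows from Theorem \ref{known}.1. That theorem also gives $p_n(Z)\psi=O_b(1)$. Interpolation on unit cubes in $(\log u,\log y,\omega)$ then yields $p_n(Z)\psi=O_b(x_Z^n)$.

\emph{The third estimate.} In the coordinates $(u,r,\omega)$ the wave equation is
$$2\partial_u\partial_r\psi=r^{-1}\partial_r\big(\Delta\partial_r(\psi/r)\big)+r^{-2}\Delta_{\mathbb S^2}\psi .$$
With $x=1/y$ it takes the form $\partial_u\partial_x\psi=\mathcal Q\psi$. Here $\mathcal Q$ is a polynomial in $x\partial_x$ and the rotations, whose coefficients are smooth functions of $x$ up to $x=0$. It follows that $\partial_u\partial_x^n\psi$ is a sum of such operators applied to $\partial_x^j\psi$ with $j<n$.

Recall that $\psi=0$ for $u\le u_0$. Starting from Theorem \ref{known}.1 and integrating in $u$, we find by induction that $\partial_x^n\psi=O(\langle u\rangle^n)$, together with all its derivatives along $\langle u\rangle\partial_u$, $x\partial_x$ and the rotations. Since
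$$x^n\partial_x^n=(-1)^n\prod_{i=0}^{n-1}(y\partial_y+i),$$
the left side of the third estimate is $O_b((u/y)^n)$. It is also $O_b(1)$, and $\min(1,u/y)\le2u/(u+y)$.\qed

\end{document}
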